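\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\b}{\mathrm{b}}

\title{On the density of prime Hecke orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the points $(p+i)/N$, with $p\le N$ prime, become dense in $\mathrm{SL}_2(\mathbb{Z})\backslash\mathrm{SL}_2(\mathbb{R})$ as $N\to\infty$. More precisely, each of their limiting distributions lies between $\frac{1}{100}$ and $\frac94$ times the Haar measure. The density was established by Sarnak and Ubis under the Ramanujan and Selberg Conjectures; our proof is unconditional.

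The main new input is a bilinear estimate of level $1/6$. The previous unconditional level was $3/19$, which Ford and Maynard have shown to be too small for a sieve to detect primes. We play Fourier coefficients of automorphic functions against the Fourier $\ell^1$-norm of the sampling measure, after enlarging the measure so that all its frequencies share an auxiliary prime factor.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Horocycles at prime times}

Let $G:=\SL_2(\R)$, $\Gamma:=\SL_2(\Z)$ and $\X:=\Gamma\backslash G$. We write $m_\X$ for the invariant probability measure on $\X$ and $\X^\ast$ for the one-point compactification of $\X$. Put
$$u(x):=\begin{pmatrix}1&x\\&1\end{pmatrix},\quad a(y):=\begin{pmatrix}y^{1/2}&\\&y^{-1/2}\end{pmatrix},\quad x\in\R,\ y>0.$$
For $N\in\N$ the point $\Gamma a(1/N)$ has period $N$ under the time-one map of the horocycle flow. Its orbit consists of the \emph{Hecke points}
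$$\Gamma a(1/N)u(j)=\Gamma u(j/N)a(1/N),\quad 1\le j\le N,$$
which lie over $(j+i)/N$ and equidistribute in $\X$ as $N\to\infty$. Sarnak--Ubis \cite{SU} studied the part of the orbit that is visited at prime times, that is, the measures
$$\nu_N:=\frac{1}{\pi(N)}\sum_{p\le N}\delta_{\Gamma u(p/N)a(1/N)}.$$
Assuming the Ramanujan and Selberg Conjectures for $\GL_2$ over $\Q$, they proved in \cite[Theorem 1.3]{SU} that every weak-$^\ast$ limit $\nu$ of the $\nu_N$ satisfies $\frac15 m_\X\le\nu\le\frac95m_\X$. The following was left open; see also the discussion after \cite[Theorem 2.7]{FM}.

\begin{problem}\label{prob}
Prove unconditionally that the prime Hecke orbits become dense in $\X$ and, more strongly, that every limit of the $\nu_N$ dominates a positive multiple of $m_\X$.
\end{problem}

\subsection{Main results}

Our first theorem solves Problem \ref{prob}.

\begin{theorem}\label{thm:main}
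Every weak-$^\ast$ limit $\nu$ on $\X^\ast$ of the measures $\nu_N$, as $N\to\infty$, satisfies
$$\tfrac{1}{100}\,m_\X\le\nu\le\tfrac94\,m_\X.$$
\end{theorem}

The proof uses little about the step $1/N$. We call $(N,\alpha,y)\in\N\times\R\times\R_{>0}$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
\frac{1}{2N}\le y\le\frac1N\quad\text{and}\quad\Big|\alpha-\frac bN\Big|\le\frac1{N^2}\ \text{ for some integer $b$ coprime to $N$}.
\end{equation}
Theorem \ref{thm:main} follows from the case $\alpha=y=1/N$, $P=N$ of the next result.

\begin{theorem}\label{thm:uniform}
Let $\phi\in C(\X^\ast)$ be non-negative. There are $\delta>0$ and $N_0$, depending only on $\phi$, such that
$$\frac{1}{100}\,m_\X(\phi)\le\frac{1}{\pi(P)}\sum_{p\le P}\phi(u(p\alpha)a(y))\le\frac94\,m_\X(\phi)$$
for every admissible $(N,\alpha,y)$ with $N\ge N_0$ and every $N^{1-\delta}\le P\le N$.
\end{theorem}

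Theorem \ref{thm:uniform} covers closed horocycles of any large real length $T$, by taking $\alpha=y=1/T$ and $N=\lfloor T\rfloor$. It covers the points $(bp+i)/N$ uniformly in $b$ coprime to $N$. It also applies to any fixed irrational $\alpha$, with $N$ running over the denominators of its convergents.

The arithmetic content of the paper is the following pair of estimates. We write $n\sim D$ for $D<n\le 2D$.

\begin{theorem}\label{thm:sums}
Let $\phi$ be a real smooth function on $\X$ that is constant outside a compact set and has $m_\X(\phi)=0$. Let $(N,\alpha,y)$ be admissible and put $F(x):=\phi(u(x)a(y))$.
\begin{enumerate}
\item For $1\le D\le P\le N$ and $\epsilon>0$ we have
\begin{equation}\label{eq:typeI}
\sum_{d\le D}\Big|\sum_{n\le P/d}F(dn\alpha)\Big|\ll_{\phi,\epsilon}N^{3/4+\epsilon}D^{1/2}.
\end{equation}
\item For $\eta>0$, $N^\eta\le D\le N^{1/6-\eta}$, and any complex numbers $|\beta_n|\le1$ we have
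\begin{equation}\label{eq:typeII}
\sum_{m\le N/D}\Big|\sum_{n\sim D}\beta_nF(mn\alpha)\Big|\ll_{\phi,\eta}N^{1-\eta/5}.
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{The role of the exponent $1/6$}

The linear estimate \eqref{eq:typeI} has level $1/2$, the same as in \cite{SU}. For the bilinear sums, Sarnak--Ubis reach the level $1/5$ conditionally and $3/19$ unconditionally. Ford--Maynard \cite[Theorem 2.7]{FM} showed that, for bounded sequences with linear level $1/2$, the least bilinear level that guarantees primes lies between $0.1616$ and $0.1663$. Since
$$\tfrac3{19}=0.1578\ldots<0.1616\quad\text{and}\quad 0.1663<\tfrac16,$$
no refinement of the sieve alone could solve Problem \ref{prob} from those estimates, whereas \eqref{eq:typeII} clears the threshold. To obtain explicit constants and keep the paper self-contained, we give in \S\ref{sec:sieve} a direct sieve at level $1/6$, whose numerics can be checked by hand.

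We do not prove that $\nu_N\to m_\X$. By the sieve of Duke--Friedlander--Iwaniec \cite{DFI95} this would follow from the bilinear level $1/3$. Our constants are also weaker than the conditional ones in \cite{SU}.

\subsection{Ideas and comparison with other work}

Our starting point is the method of Datta--Jana \cite{DJ} for equidistribution of expanding horocycles with respect to a singular measure $\mu$. One writes
\begin{equation}\label{eq:plancherel}
\int\phi(u(x)a(y))\d\mu(x)=\sum_{k\in\Z}\widehat\phi_y(k)\int e(kx)\d\mu(x),
\end{equation}
where $e(x):=\exp(2\pi ix)$ and
\begin{equation}\label{eq:def-coefficient}
\widehat\phi_y(k):=\int_0^1\phi(u(x)a(y))e(-kx)\d x.
\end{equation}
Automorphic theory bounds $\widehat\phi_y(k)$, and only the Fourier $\ell^1$-norm of $\mu$ remains. At best this handles norms smaller than $y^{-1/2}$. By a theorem of Vaughan \cite{Vau} the primes lie exactly at that boundary. We therefore apply the method to the measures produced by a sieve. For the linear sums it applies directly.

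For the bilinear sums put $V(x):=\sum_{n\sim D}\beta_nF(nx)$. By Cauchy--Schwarz we need the mean of $|V|^2$ over the points $m\alpha$, $m\le N/D$, to be a little smaller than $D^2$. Each product $F(n_1x)F(n_2x)$ is the restriction of a function $\Phi$ on $\Gamma_0(n_1n_2)\backslash G$ to the horocycle of height $Y\asymp(ND)^{-1}$. The sampling measure has about $D^2$ relevant frequencies $k$, of size up to $ND$. The coefficients $\widehat\Phi_Y(k)$ are shifted convolution sums. In \cite{SU} they are estimated spectrally, following Blomer--Harcos \cite{BH}, and bounds towards the Ramanujan Conjecture at the large integers $k$ enter. Weil's bound alone gives $\widehat\Phi_Y(k)\ll Y^{1/4}$, which leads only to the level $1/7$.

The new step exploits the positivity of $|V|^2$. We pick a prime $r$ slightly smaller than $D$ and enlarge the sampling set to
$$\{m\alpha+j/r\mid m\le N/D,\ j\bmod r\}.$$
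This loses a factor $r$. On the zero frequency the loss is affordable, because $\int_0^1|V|^2$ is only about $D$. On the other frequencies it is recovered, because only the multiples of $r$ survive. For those we extract the factor $r$ with a Hecke operator. The Ramanujan Conjecture is known on average over $r$, so a suitable $r$ gives $\widehat\Phi_Y(k)\ll(Y/r)^{1/4}$. The resulting condition $D^2(Y/r)^{1/4}<1$ is $D<N^{1/6}$.

Several ingredients have precedents. Pairing with a Poincar\'e series and estimating its norm is the approach of \cite{DFI95} to quadratic congruences; see also Grimmelt--Merikoski \cite{GM}. Hecke relations are used to pull a common factor out of Fourier coefficients by Blomer--Mili\'cevi\'c \cite{BM} and Assing--Blomer--Li \cite{ABL}, and enlarging a family by an auxiliary prime is familiar from large sieve inequalities \cite{HB}. Our sieve weights have the general shape considered in \cite{FM}.

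\subsection{Background}

Non-periodic horocycle orbits in $\X$ are conjectured to equidistribute at prime times. For these orbits \cite[Theorem 1.1]{SU} bounds every limit measure by $10\,m_\X$, and Kanigowski--Radziwi{\l}{\l} \cite{KR} prove density under the Hardy--Littlewood Conjecture. Bourgain--Sarnak--Ziegler \cite{BSZ} proved disjointness from the M\"obius function, and Forni--Kanigowski--Radziwi{\l}{\l} \cite{FKR} treat products of two primes. Without the restriction to primes, the points $n\alpha+iy$ were studied by Marklof--Str\"ombergsson \cite{MS}.

\section{Application to a Problem of Linnik}

By a theorem of Linnik and Skubenko, the integral matrices of determinant $N$, rescaled by $N^{-1/2}$, become dense in $G$. Let $N$ be prime. Following \cite{SU}, we attach to such a matrix $A=(A_{ij})$ with $N\nmid A_{11}$ the integer $0\le b_1(A)<N$ determined by $A_{11}b_1(A)\equiv A_{12}\bmod N$. It describes the kernel of $A$ modulo $N$. The density statement of \cite[Corollary 1.4]{SU} now holds unconditionally.

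\begin{corollary}
Let $O\subset G$ be open and non-empty. For every sufficiently large prime $N$ there are $\gg_O N/\log N$ integral matrices $A$ of determinant $N$ such that $N^{-1/2}A\in O$ and $b_1(A)$ is prime.
\end{corollary}

\begin{proof}
Shrinking $O$, we may assume that it is bounded and that the top left entry does not vanish on it. By Theorem \ref{thm:uniform} there are $\gg_O N/\log N$ primes $p<N$ such that $\gamma u(p/N)a(1/N)\in O$ for some $\gamma\in\Gamma$. This element equals $N^{-1/2}A$ with $A=\gamma\left(\begin{smallmatrix}1&p\\0&N\end{smallmatrix}\right)$. As $0<|A_{11}|\ll_O\sqrt N$, we have $N\nmid A_{11}$, and $b_1(A)=p$.
\end{proof}

\section{Fourier Theoretic Preliminaries}

Throughout, $\epsilon$ is an arbitrarily small positive number, not always the same. In \S\S3--6 implied constants may depend on $\epsilon$, $\phi$ and $\eta$. The letters $p$ and $r$ denote primes, $\tau$ is the divisor function, and $\|\theta\|$ is the distance from $\theta$ to $\Z$.

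\begin{lemma}\label{lem:sampling}
Let $(N,\alpha,y)$ be admissible and $X\ge N$.
\begin{enumerate}
\item For $D\ge1$ there are $O(DX/N)$ integers $|k|\le X$ with $\|k\alpha\|\le D/N$.
\item If $T$ is a trigonometric polynomial of degree at most $2N$, then
$$\sum_{|k|\le X}|T(k\alpha)|\ll X\|T\|_{L^1(\R/\Z)}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:admissible} we have $\|(k-k')\alpha\|\ge1/(2N)$ whenever $0<|k-k'|\le N/2$. So $[-X,X]$ splits into $O(X/N)$ blocks, in each of which the points $k\alpha$ are $1/(2N)$-separated modulo $1$. This gives (1). For (2), we bound $|T(k\alpha)|$ by the mean of $|T|$ plus the integral of $|T'|$ over the interval of length $1/(2N)$ centred at $k\alpha$. Each block then contributes at most $2N\|T\|_1+\|T'\|_1$, which is $O(N\|T\|_1)$ by Bernstein's inequality.
\end{proof}

We fix a non-negative Schwartz function $w$ on $\R$ such that $w\ge1$ on $[0,1]$ and the Fourier transform of $w$ is supported in $[-1,1]$. For $M\ge1$, Poisson summation gives
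\begin{equation}\label{eq:poisson}
\sum_{m\in\Z}w(m/M)e(m\theta)\ll M\,\mathbf 1_{\|\theta\|\le1/M}.
\end{equation}

\section{Automorphic Preliminaries}

\subsection{Measures and Sobolev norms}

In the coordinates $g=u(x)a(y)\mathbf{k}$ we use the Haar measure $y^{-2}\d x\d y\d\mathbf{k}$, where $\d\mathbf{k}$ is the probability measure on $\mathrm{SO}_2(\R)$. For $q\in\N$ the space $\X_q:=\Gamma_0(q)\backslash G$ has volume $O(q^{1+\epsilon})$.

Let $C_\b^\infty(\X_q)$ be the space of smooth functions on $\X_q$ that are bounded together with all their derivatives along $\mathfrak{sl}_2(\R)$, acting on the right. For such a function $\Psi$ we put
$$S_d(\Psi):=\sum_{Z}\|Z\Psi\|_2,$$
where $Z$ runs over the monomials of degree at most $d$ in a fixed basis of $\mathfrak{sl}_2(\R)$. Here $\|\cdot\|_2$ refers to the invariant \emph{probability} measure on $\X_q$. We define $\widehat\Psi_Y(k)$ as in \eqref{eq:def-coefficient}. Since $u(x+t)a(Y)=u(x)a(Y)u(t/Y)$, integration by parts gives
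\begin{equation}\label{eq:tail}
\widehat\Psi_Y(k)\ll_j(|k|Y)^{-j},\quad k\ne0,\ j\ge0,
\end{equation}
with a constant depending only on the sup-norms of the derivatives of $\Psi$ of order at most $j$.

\subsection{Hecke eigenvalues}

For a cuspidal representation $\pi$ let $\lambda_\pi(n)$ be its normalized Hecke eigenvalues and $\sigma_\pi$ its Casimir eigenvalue. If $\pi$ has trivial central character and conductor dividing $q$, then
\begin{equation}\label{eq:second-moment}
\sum_{n\le X}|\lambda_\pi(n)|^2\ll X\big(qX(1+|\sigma_\pi|)\big)^\epsilon.
\end{equation}
This is due to Iwaniec for Maass forms, see \cite[Proposition 19.6]{DFI02}, and follows from Deligne's bound for holomorphic forms. In level one we also need the well-known fourth moment.

\begin{lemma}\label{lem:fourth-moment}
For cuspidal $\pi$ of level one we have
$$\sum_{n\le X}|\lambda_\pi(n)|^4\ll X^{1+\epsilon}(1+|\sigma_\pi|)^{O(1)}.$$
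\end{lemma}

\begin{proof}
Let $s=1+\epsilon$. The bound $|\lambda_\pi(n)|\le\tau(n)n^{7/64}$ of Kim--Sarnak \cite{KS} gives $\sum_p\sum_{j\ge2}|\lambda_\pi(p^j)|^4p^{-j}\ll1$. The Hecke relation gives $|\lambda_\pi(p)|^4\le2+2|\lambda_\pi(p^2)|^2$. By Gelbart--Jacquet \cite{GJ}, $\Pi:=\mathrm{Sym}^2\pi$ is cuspidal on $\GL_3$. The Dirichlet series $\log L(s,\Pi\times\widetilde\Pi)$ has non-negative coefficients, and the one at $p$ is $|\lambda_\pi(p^2)|^2$. By multiplicativity,
$$\sum_{n\ge1}\frac{|\lambda_\pi(n)|^4}{n^s}\ll\exp\Big(\sum_p\frac{|\lambda_\pi(p)|^4}{p^s}\Big)\le\zeta(s)^2L(s,\Pi\times\widetilde\Pi)^2.$$
Finally, $L(1+\epsilon,\Pi\times\widetilde\Pi)\ll(1+|\sigma_\pi|)^{O(1)}$ by the functional equation and the Phragm\'en--Lindel\"of principle; see \cite{Bru} for a sharper bound.
\end{proof}

\subsection{Fourier coefficients in level one}

\begin{lemma}\label{lem:level-one}
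Let $\phi$ be as in Theorem \ref{thm:sums}. For $0<y\le1$ and $X\ge1/y$ we have
$$\widehat\phi_y(0)\ll y^{1/2}\quad\text{and}\quad\Big(\sum_{|k|\le X}|\widehat\phi_y(k)|^4\Big)^{1/4}\ll y^{1/2}X^{1/4+\epsilon}.$$
\end{lemma}

\begin{proof}
We use the following standard facts, collected in \cite[\S4]{DJ}; see also \cite{CPS} and \cite[\S2.6, Proposition 3.2.3]{MV}. The function $\phi$ has a spectral expansion in normalized cusp forms and unitary Eisenstein series $\varphi$ of pure weight, which converges absolutely and locally uniformly. There is no constant component, since $m_\X(\phi)=0$. The coefficients $\langle\phi,\varphi\rangle$ decay faster than any power of the weight and the Casimir eigenvalue.

For $k\neq0$ and $\varphi\in\pi$ one has
$$\widehat\varphi_y(k)=\frac{\lambda_\pi(|k|)}{\sqrt{|k|}}W_\varphi(ky),\qquad W_\varphi(t)\ll|t|^{1/2-\epsilon},\qquad\widehat\varphi_y(0)\ll y^{1/2},$$
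with constants growing polynomially in the weight and the Casimir eigenvalue. The bound for the Whittaker function $W_\varphi$ is unconditional, because $\SL_2(\Z)$ has no exceptional eigenvalues. In the Eisenstein case $|\lambda_\pi(n)|\le\tau(n)$.

These facts give the first claim and, for $k\ne0$ and every $A>0$,
$$\widehat\phi_y(k)\ll_A y^{1/2-\epsilon}\Big(\tau(|k|)+\sum_{\pi\text{ cuspidal}}\frac{|\lambda_\pi(|k|)|}{(1+|\sigma_\pi|)^{A}}\Big).$$
We take $A$ large and conclude by Minkowski's inequality, Lemma \ref{lem:fourth-moment}, and Weyl's law.
\end{proof}

\subsection{Fourier coefficients in level $q$}

Here we use only Weil's bound for Kloosterman sums \cite[Corollary 11.12]{IK}, namely
\begin{equation}\label{eq:weil}
|S(k,k;c)|\le\tau(c)(k,c)^{1/2}c^{1/2}.
\end{equation}

\begin{lemma}\label{lem:level-q}
For $\Psi\in C_\b^\infty(\X_q)$, $0<Y\le1$ and $k\ne0$ we have
$$|\widehat\Psi_Y(k)|^2\ll(q|k|/Y)^\epsilon\left(qY+(k,q)^{1/2}Y^{1/2}\right)S_2(\Psi)^2.$$
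\end{lemma}

\begin{proof}
Let $U:=\{u(j)\mid j\in\Z\}$ and $\Omega:=\{g\in G\mid Y/2\le\Im(gi)\le2Y\}$. Put
$$W(g):=\int_0^1\Psi(u(x)g)e(-kx)\d x,\quad h:=W\mathbf 1_\Omega,\quad J(\Psi):=\int_{U\backslash G}|h|^2\d g.$$
Then $h(u(x)g)=e(kx)h(g)$. The Poincar\'e series $\mathcal P(g):=\sum_{\gamma\in U\backslash\Gamma_0(q)}h(\gamma g)$ is bounded, as $U\backslash\Omega$ is compact. By unfolding,
\begin{equation}\label{eq:unfold}
J(\Psi)=\int_{U\backslash G}\Psi\overline h\d g=\int_{\X_q}\Psi\overline{\mathcal P}\d g,\qquad\int_{\X_q}|\mathcal P|^2\d g=\int_{U\backslash G}\overline h\,\mathcal P\d g.
\end{equation}

We expand $\mathcal P$ in the last integral. The cosets $\pm U$ contribute at most $2J(\Psi)$. Any other coset is determined by its bottom row $(c,d)$, where $c\ne0$, $q\mid c$ and $(c,d)=1$. It is represented by
$$u(\overline d/c)\,w_c\,u(d/c),\qquad w_c:=\begin{pmatrix}&-1/c\\c&\end{pmatrix},\quad d\overline d\equiv1\bmod c.$$
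We unfold the sum over $d$ in each residue class modulo $c$ and substitute $g\mapsto u(-d/c)g$. The cosets with a given $c$ then contribute
$$S(k,k;|c|)\,I_c,\qquad I_c:=\int_G\overline{h(g)}h(w_cg)\d g.$$

Let $z=gi$. If $g$ and $w_c^{\pm1}g$ both lie in $\Omega$, then $\Im z/|cz|^2\ge Y/2$, and so $|z|\le2/|c|$. As $|z|\ge Y/2$, we see that $I_c=0$ unless $|c|\le4/Y$. Moreover, $|h|$ does not depend on $\Re z$, so Cauchy--Schwarz gives
$$|I_c|\le\int_{|\Re(gi)|\le2/|c|}|h(g)|^2\d g=\frac{4}{|c|}J(\Psi).$$
Writing $|c|=qs$ and using \eqref{eq:weil} with $(k,qs)\le(k,q)(k,s)$, we get
\begin{align*}
\int_{\X_q}|\mathcal P|^2\d g&\ll J(\Psi)\Big(1+Y^{-\epsilon}\frac{(k,q)^{1/2}}{q^{1/2}}\sum_{s\le4/(qY)}\frac{(k,s)^{1/2}}{s^{1/2}}\Big)\\
&\ll J(\Psi)\Big(1+(|k|/Y)^\epsilon\frac{(k,q)^{1/2}}{qY^{1/2}}\Big).
\end{align*}
Applying Cauchy--Schwarz to the first identity in \eqref{eq:unfold} and recalling the volume of $\X_q$, we obtain
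\begin{equation}\label{eq:J}
J(\Psi)\ll(q|k|/Y)^\epsilon\left(q+(k,q)^{1/2}Y^{-1/2}\right)\|\Psi\|_2^2.
\end{equation}

Finally, let $B$ be a fixed small ball around the identity of $G$. Then $a(Y)B\subset\Omega\cap\{g\mid|\Re(gi)|\le Y\}$. The Sobolev inequality in dimension three, applied to $g\mapsto W(a(Y)g)$ on $B$, yields
$$|\widehat\Psi_Y(k)|^2=|W(a(Y))|^2\ll\sum_{\deg Z\le2}\int_{a(Y)B}|ZW|^2\d g\le2Y\sum_{\deg Z\le2}J(Z\Psi).$$
The lemma follows from \eqref{eq:J} for the functions $Z\Psi$.
\end{proof}

\subsection{Hecke operators}

For a prime $r\nmid q$ the Hecke operator on $C_\b^\infty(\X_q)$ is
$$T_r\Psi(g):=r^{-1/2}\Big(\Psi(a(r)g)+\sum_{j\bmod r}\Psi(u(j/r)a(1/r)g)\Big).$$
Computing the $k$-th Fourier coefficient of both sides at height $rY$, we find
\begin{equation}\label{eq:hecke}
\widehat\Psi_Y(rk)=r^{-1/2}\,\widehat{(T_r\Psi)}_{rY}(k)-r^{-1}\,\widehat\Psi_{r^2Y}(k/r),
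\end{equation}
where the last term is absent unless $r\mid k$.

\begin{lemma}\label{lem:hecke-average}
If $\Psi\in C_\b^\infty(\X_q)$ has mean zero and $L\ge1$, then
$$\sum_{r\sim L,\ r\nmid q}S_2(T_r\Psi)^2\ll L(qL)^\epsilon S_4(\Psi)^2.$$
\end{lemma}

\begin{proof}
The orthogonal complement of the constants in $L^2(\X_q)$ decomposes into cuspidal and unitary Eisenstein representations. On each of them the Casimir operator and all $T_r$ with $r\nmid q$ act by scalars. The scalar for $T_r$ is $\lambda_\pi(r)$ in the cuspidal case and has absolute value at most $2$ in the Eisenstein case. The Casimir operator has degree two, so Plancherel's formula and \eqref{eq:second-moment} give
$$\sum_{r\sim L,\ r\nmid q}\|T_r\Psi\|_2^2\ll L(qL)^\epsilon S_2(\Psi)^2.$$
We apply this to $Z\Psi$ for $\deg Z\le2$. These functions have mean zero, and $ZT_r\Psi=T_rZ\Psi$.
\end{proof}

\section{Linear Sums}

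In this section and the next we keep the notation of Theorem \ref{thm:sums}. The Fourier coefficients of $F$ are the $\widehat\phi_y(k)$. The following is a discrete form of the argument based on \eqref{eq:plancherel}.

\begin{prop}\label{prop:transfer}
For any $T(\theta)=\sum_{1\le n\le N}c_ne(n\theta)$ we have
$$\sum_{n\le N}c_nF(n\alpha)\ll N^{1/2+\epsilon}\|T\|_1^{1/2}\|T\|_2^{1/2}.$$
\end{prop}

\begin{proof}
The left-hand side equals $\sum_k\widehat\phi_y(k)T(k\alpha)$. By \eqref{eq:tail} and $\|T\|_\infty\le N\|T\|_1$, the terms with $|k|>X:=N^{1+\epsilon}$ contribute $O(\|T\|_1)$, which is acceptable. By H\"older's inequality the remaining terms contribute at most
$$\Big(\sum_{|k|\le X}|\widehat\phi_y(k)|^4\Big)^{1/4}\Big(\sum_{|k|\le X}|T(k\alpha)|\Big)^{1/2}\Big(\sum_{|k|\le X}|T(k\alpha)|^2\Big)^{1/4}.$$
The first factor is $O(N^{-1/4+\epsilon})$ by Lemma \ref{lem:level-one}. For the other two we apply Lemma \ref{lem:sampling} to $T$ and to $T^2$.
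\end{proof}

\begin{proof}[Proof of \eqref{eq:typeI}]
Choose signs $\varepsilon_d$ that remove the absolute values, and put
$$T(\theta):=\sum_{d\le D}\varepsilon_d\sum_{n\le P/d}e(dn\theta).$$
Each inner sum has $L^1$-norm $O(\log 2N)$, so $\|T\|_1\ll DN^\epsilon$. The coefficients of $T$ are bounded by the divisor function, so $\|T\|_2\ll N^{1/2+\epsilon}$. Now we apply Proposition \ref{prop:transfer}.
\end{proof}

\section{Bilinear Sums}

We now prove \eqref{eq:typeII}, for which we may assume that $N$ is large. Put
$$M:=N/D,\qquad Y:=y/D,\qquad L:=DN^{-\eta/2}\ge N^{\eta/2}.$$
For $\mathbf n=(n_1,n_2)$ with $n_1,n_2\sim D$ let
$$\Phi^{\mathbf n}(g):=\phi\big(a(n_1)\,g\,a(D/n_1)\big)\,\phi\big(a(n_2)\,g\,a(D/n_2)\big).$$
Since $a(n)\Gamma_0(n)a(n)^{-1}\subset\Gamma$, this is a function on $\X_{n_1n_2}$. The elements $a(D/n_i)$ lie in a fixed compact set, so every derivative of $\Phi^{\mathbf n}$ is bounded uniformly in $\mathbf n$. We have
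\begin{equation}\label{eq:restriction}
\Phi^{\mathbf n}(u(x)a(Y))=F(n_1x)F(n_2x).
\end{equation}
Let $\Psi^{\mathbf n}$ be $\Phi^{\mathbf n}$ minus its mean over $\X_{n_1n_2}$. Then $S_4(\Psi^{\mathbf n})\ll1$, and the two functions have the same Fourier coefficients at $k\ne0$.

\subsection{The auxiliary prime}

For a prime $r$ we define
$$\K_r:=\left\{k\in r\Z\mid0<|k|\le DN^{1+\epsilon},\ \|k\alpha\|\le1/M\right\}.$$
We write $\sum_{\mathbf n}^{(r)}$ for the sum over all $n_1,n_2\sim D$ with $r\nmid n_1n_2$.

\begin{lemma}\label{lem:good-prime}
There is a prime $r\sim L$ such that
$$\#\K_r\ll\frac{D^2N^\epsilon}{L}\quad\text{and}\quad{\sum_{\mathbf n}}^{(r)}S_2(T_r\Psi^{\mathbf n})^2\ll D^2N^\epsilon.$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:sampling} there are $O(D^2N^\epsilon)$ integers $0<|k|\le DN^{1+\epsilon}$ with $\|k\alpha\|\le1/M$. Each of them has $O(\log N)$ prime factors. This and Lemma \ref{lem:hecke-average} give
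$$\sum_{r\sim L}\#\K_r\ll D^2N^\epsilon,\qquad\sum_{r\sim L}{\sum_{\mathbf n}}^{(r)}S_2(T_r\Psi^{\mathbf n})^2\ll LD^2N^\epsilon.$$
There are $\gg L/\log L$ primes $r\sim L$. In each of the two sums at most a third of them contribute more than three times the average. Any remaining prime works.
\end{proof}

From now on $r$ is this prime.

\begin{lemma}\label{lem:gain}
For every $k\in\K_r$ we have
$${\sum_{\mathbf n}}^{(r)}|\widehat{\Phi}^{\mathbf n}_Y(k)|\ll D^2N^\epsilon(NDL)^{-1/4}.$$
\end{lemma}

\begin{proof}
Let $q=n_1n_2$. We apply \eqref{eq:hecke} to $\Psi^{\mathbf n}$ with $k/r$ in place of $k$, and then Lemma \ref{lem:level-q} at the heights $rY$ and $r^2Y$. Both heights are at most $1$. Moreover,
$$q(r^2Y)^{1/2}\ll D^{5/2}N^{-1/2}\le1,$$
so at both heights the second term in Lemma \ref{lem:level-q} dominates the first. Hence
\begin{align*}
\widehat{\Phi}^{\mathbf n}_Y(k)&\ll N^\epsilon(k,q)^{1/4}\left(r^{-1/2}(rY)^{1/4}S_2(T_r\Psi^{\mathbf n})+r^{-1}(r^2Y)^{1/4}\right)\\
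&\ll N^\epsilon(Y/r)^{1/4}(k,q)^{1/4}\left(1+S_2(T_r\Psi^{\mathbf n})\right).
\end{align*}
We have $Y/r\asymp(NDL)^{-1}$ and
$$\sum_{n_1,n_2\sim D}(k,n_1n_2)^{1/2}\le\Big(\sum_{n\le2D}(k,n)\Big)^2\le4D^2\tau(|k|)^2.$$
The claim follows from Cauchy--Schwarz and Lemma \ref{lem:good-prime}.
\end{proof}

\subsection{Enlarging the measure}

\begin{proof}[Proof of \eqref{eq:typeII}]
The terms with $r\mid n$ contribute $O(MD/r)=O(N^{1-\eta/2})$ to \eqref{eq:typeII}. For the others put
$$V(x):=\sum_{n\sim D,\ r\nmid n}\beta_nF(nx),\qquad v(k):=\int_0^1|V(x)|^2e(-kx)\d x.$$
By positivity and then \eqref{eq:poisson},
\begin{equation}\label{eq:enlarge}
\sum_{m\le M}|V(m\alpha)|^2\le\sum_{m\in\Z}w\Big(\frac mM\Big)\sum_{j\bmod r}\Big|V\Big(m\alpha+\frac jr\Big)\Big|^2\ll ML\sum_{\substack{k\in r\Z\\\|k\alpha\|\le1/M}}|v(k)|.
\end{equation}

We begin with $k=0$. Since $F\ll1$ and $F'\ll N$, we have $\sum_l(1+l^2/N^2)|\widehat\phi_y(l)|^2\ll1$. By Parseval, Cauchy--Schwarz, the divisor bound and Lemma \ref{lem:level-one},
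\begin{align*}
v(0)&\ll D^2|\widehat\phi_y(0)|^2+\sum_{k\ne0}\Big(\sum_{n\sim D,\ n\mid k}|\widehat\phi_y(k/n)|\Big)^2\\
&\ll\frac{D^2}{N}+\sum_{n\sim D}\sum_{l\ne0}|nl|^\epsilon|\widehat\phi_y(l)|^2\ll DN^\epsilon.
\end{align*}

For $k\ne0$, \eqref{eq:restriction} gives $|v(k)|\le\sum_{\mathbf n}^{(r)}|\widehat{\Phi}^{\mathbf n}_Y(k)|$. By \eqref{eq:tail} with $j$ large, the sum of $|v(k)|$ over $|k|>DN^{1+\epsilon}$ is $O(1)$. The remaining frequencies in \eqref{eq:enlarge} form the set $\K_r$, and Lemmas \ref{lem:good-prime} and \ref{lem:gain} give
$$\sum_{k\in\K_r}|v(k)|\ll N^\epsilon\frac{D^4}{L}(NDL)^{-1/4}.$$
Altogether,
$$\sum_{m\le M}|V(m\alpha)|^2\ll MD^2N^\epsilon\bigg(\frac LD+\Big(\frac{D^7}{NL}\Big)^{1/4}\bigg).$$
Here $L/D=N^{-\eta/2}$ and $D^7/(NL)=D^6N^{-1+\eta/2}\le N^{-5\eta}$. By Cauchy--Schwarz,
$$\sum_{m\le M}|V(m\alpha)|\ll N^{1-\eta/4+\epsilon}.$$
This proves \eqref{eq:typeII} and completes the proof of Theorem \ref{thm:sums}.
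\end{proof}

\section{Sieving for Primes}\label{sec:sieve}

In this section implied constants are absolute, unless indicated otherwise.

\begin{prop}\label{prop:sieve}
Let $0<\eta<\frac1{100}$ and $\delta>0$, and let $P$ be sufficiently large in terms of $\eta$ and $\delta$. Let $\kappa$ and $\xi_n$, $n\in\N$, be numbers in $[0,1]$, and put $f_n:=\xi_n-\kappa$. Assume that
\begin{equation}\label{eq:hypI}
\sum_{d\le P^{(1-\eta)/2}}\Big|\sum_{n\le P/d}f_{dn}\Big|\le P^{1-\delta},
\end{equation}
and that for all $\frac12P^{\eta^2}\le D\le P^{1/6-\eta}$ and all $|\beta_n|\le1$,
\begin{equation}\label{eq:hypII}
\sum_{m\le P/D}\Big|\sum_{n\sim D}\beta_nf_{mn}\Big|\le P^{1-\delta}.
\end{equation}
Then
$$0.0108\,\kappa-O(\eta)\le\frac1{\pi(P)}\sum_{p\le P}\xi_p\le2.247\,\kappa+O(\eta).$$
\end{prop}

We keep these hypotheses until the proposition is proved, and put
$$z:=P^{1/6-\eta},\qquad R:=P^{1/2-\eta}.$$
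Let $\rho_t(n)$ be the indicator function of the integers with no prime factor less than $t$. We recall two classical facts; see \cite[\S3.2, \S7.2]{MoV}. First,
\begin{equation}\label{eq:rough-upper}
\sum_{n\le x}\rho_t(n)\ll\frac{x}{\log t},\quad x\ge t\ge2.
\end{equation}
Second, as $t\to\infty$, uniformly for $s$ in compact subsets of $(1,\infty)$,
\begin{equation}\label{eq:buchstab}
\sum_{n\le t^s}\rho_t(n)=(\omega(s)+o(1))\frac{t^s}{\log t}.
\end{equation}
Here $\omega$ is Buchstab's function: $s\omega(s)=1$ on $[1,2]$, and $(s\omega(s))'=\omega(s-1)$ for $s>2$.

\subsection{Sifted sums}

\begin{lemma}\label{lem:sifted}
Let $H(n)=\sum_{d\mid n,\ d\le R}c_d$ with $c_d\ll1$. Then
$$\sum_{n\le P}\rho_z(n)H(n)f_n\ll\frac{\eta P}{\log P}.$$
\end{lemma}

\begin{proof}
The sum equals $\sum_{d\le R}c_d\rho_z(d)\sum_{n\le P/d}\rho_z(n)f_{dn}$. Let $z_0:=P^{\eta^2}$. Classifying $n$ by its least prime factor, we have
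\begin{equation}\label{eq:identity}
\rho_z(n)=\rho_{z_0}(n)-\sum_{\substack{n=pl\\z_0\le p<z}}\rho_p(l).
\end{equation}

For the first term we use the fundamental lemma of sieve theory \cite[Lemma 6.3]{IK}. It provides weights $|\lambda_l^\pm|\le1$, supported on the integers $l\le P^{\eta/2}$ composed of primes less than $z_0$, with
$$\sum_{l\mid n}\lambda_l^-\le\rho_{z_0}(n)\le\sum_{l\mid n}\lambda_l^+,\qquad\sum_l\frac{\lambda_l^+-\lambda_l^-}{l}\ll\frac{\exp(-1/(2\eta))}{\log z_0}\ll\frac{\eta}{\log P}.$$
As $|f_n|\le1$ and $\sum_{d\le R}\rho_z(d)/d\ll1$, replacing $\rho_{z_0}(n)$ by $\sum_{l\mid n}\lambda_l^+$ causes an error
$$\ll\sum_{d\le R}\rho_z(d)\Big(\frac{\eta P}{d\log P}+P^{\eta/2}\Big)\ll\frac{\eta P}{\log P}.$$
The resulting sum has moduli $dl\le P^{(1-\eta)/2}$, each occurring at most once. It is $O(P^{1-\delta})$ by \eqref{eq:hypI}.

For the second term in \eqref{eq:identity} we split the range of $p$ into $O(\log P)$ pieces $p\sim D$ with $z_0/2\le D\le z$. In such a piece $dl\le P/D$. The conditions $\rho_p(l)=1$ and $dlp\le P$ amount to a single inequality $p\le t(d,l)$, where we may take $t(d,l)\le2D$. We write
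$$\mathbf 1_{p\le t}=\int_0^1e(p\theta)\sum_{1\le j\le t}e(-j\theta)\d\theta,$$
and note that the geometric sum is $O(\min(D,\|\theta\|^{-1}))$ uniformly in $t\le2D$. With $m=dl$, the piece is therefore
$$\ll\int_0^1\min(D,\|\theta\|^{-1})\sum_{m\le P/D}\tau(m)\Big|\sum_{\substack{p\sim D\\z_0\le p<z}}e(p\theta)f_{mp}\Big|\d\theta.$$
By \eqref{eq:hypII} and the divisor bound, all the pieces together contribute $O(P^{1-\delta/2})$.
\end{proof}

\subsection{The weights}

Write $x(d):=\log d/\log P$ and $t_+:=\max(t,0)$, and let $\mu$ now be the M\"obius function. We define
\begin{align*}
H_0(n)&:=\sum_{d\mid n,\ d\le R}\mu(d),\\
H_1(n)&:=18\sum_{p_1<p_2,\ p_1p_2\mid n}\big(\tfrac{13}{30}-x(p_1p_2)\big)_+,\\
H^+(n)&:=1-\sum_{p\mid n,\ p\le R}x(p).
\end{align*}
Lemma \ref{lem:sifted} applies to all three. They are bounded on the integers $n\le P$ with $\rho_z(n)=1$, since those have at most six prime factors.

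We call such an $n$ \emph{regular} if it is squarefree, exceeds $P^{1-\eta}$, and has no divisor in
$$E:=[z,P^{1/6}]\cup(R,P^{1/2}].$$
By \eqref{eq:rough-upper} and dyadic summation, $\sum_{d\in E}\rho_z(d)/d\ll\eta$. Using \eqref{eq:rough-upper} again, we get
\begin{equation}\label{eq:irregular}
\sum_{\substack{n\le P\\n\text{ not regular}}}\rho_z(n)\ll\frac Pz+P^{1-\eta}+\frac{P}{\log P}\sum_{d\in E}\frac{\rho_z(d)}{d}\ll\frac{\eta P}{\log P}.
\end{equation}

\begin{lemma}\label{lem:minorant}
Let $n$ be regular. Then
$$H_0(n)=\begin{cases}1&\text{if $n$ is prime},\\-2&\text{if $n$ is a product of three primes, each at most $P^{1/2}$},\\6&\text{if $n$ is a product of five primes},\\0&\text{otherwise}.\end{cases}$$
Moreover, $H_0(n)-H_1(n)\le\mathbf 1_{n\text{ prime}}$.
\end{lemma}

\begin{proof}
Write $n=p_1\cdots p_k$ with $P^{1/6}<p_1<\dots<p_k$, so that $k\le5$. For every $d\mid n$, exactly one of $d$ and $n/d$ is at most $R$. Indeed, the smaller one is at most $P^{1/2}$ and is not in $E$, while $n>R^2$.

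If $k$ is even, then $\mu(d)=\mu(n/d)$ and so $H_0(n)=\frac12\sum_{d\mid n}\mu(d)=0$. If $k=1$, then $H_0(n)=1$. If $k=3$, the divisors up to $R$ are $1,p_1,p_2,p_1p_2$ when $p_3>P^{1/2}$, and $1,p_1,p_2,p_3$ otherwise. If $k=5$, every product of three of the primes exceeds $P^{1/2}$. The divisors up to $R$ are then those with at most two prime factors, and $H_0(n)=1-5+10=6$.

As $H_1\ge0$, it remains to note that for $k=5$,
$$H_1(n)\ge18\sum_{i<j}\big(\tfrac{13}{30}-x(p_i)-x(p_j)\big)=18\big(\tfrac{13}{3}-4x(n)\big)\ge6.\qedhere$$
\end{proof}

\subsection{Numerical estimates}

Let $g(s):=\log(s-1)/s$.

\begin{lemma}\label{lem:numerics}
We have $4\omega(4)<2.247$, and
\begin{align*}
I&:=\int_3^4g(s)\d s+\int_4^5\log\Big(\frac{3}{s-3}\Big)\frac{\d s}{s}<0.4220,\\
I'&:=18\int_2^{13/5}\Big(\frac{13}{5}-s\Big)\omega(6-s)g(s)\d s<0.1452.
\end{align*}
\end{lemma}

\begin{proof}
On $[2,4]$ we have $s^3g''(s)<-3+2\log3<0$, so the midpoint rule overestimates integrals of $g$. With step $1/4$, and rounding up, it gives
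\begin{align*}
\int_2^3g(s)\d s&\le\tfrac14(0.05543+0.13409+0.18496+0.21865)<0.1483,\\
\int_3^4g(s)\d s&\le\tfrac14(0.24121+0.25630+0.26623+0.27254)<0.2591.
\end{align*}
Hence $4\omega(4)=1+\log3+\int_2^3g(s)\d s<2.247$. The second integrand in $I$ is a product of positive, decreasing, convex functions, so it is convex. The trapezoidal rule bounds its integral by
$$\tfrac14\left(\tfrac12\cdot0.27466+0.20600+0.15404+0.11348+\tfrac12\cdot0.08110\right)<0.1629.$$
This proves the bound for $I$.

Let $c=0.5672$, so that $-\log c<c$. For $2\le s\le3$ we have
$$s\omega(s)=1+\log(s-1)\le c(s-1)-\log c\le cs.$$
The delay equation then gives $\omega(s)\le c$ for all $s\ge2$. Next, the inequality $\log(1+t)\le t-t^2/2+t^3/3$ implies $g(2+t)\le t/2-t^2/2+5t^3/12$ for $t\ge0$. Therefore
$$I'\le18c\int_0^{3/5}\Big(\frac35-t\Big)\Big(\frac t2-\frac{t^2}{2}+\frac{5t^3}{12}\Big)\d t=18c\cdot0.01422<0.1452.\qedhere$$
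\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
Since $0\le\xi_n\le1$, Lemma \ref{lem:minorant}, Lemma \ref{lem:sifted} and \eqref{eq:irregular} give
\begin{equation}\label{eq:lower}
\sum_{p\le P}\xi_p\ge\sum_{n\text{ regular}}(H_0-H_1)(n)\,\xi_n=\kappa\sum_{n\text{ regular}}(H_0-H_1)(n)+O\Big(\frac{\eta P}{\log P}\Big).
\end{equation}

By the prime number theorem, the number of products $p_1p_2p_3\le P$ with $P^{1/6}<p_1<p_2<p_3\le P^{1/2}$ is asymptotic to $P/\log P$ times
$$\frac16\iint\frac{\d x_1\d x_2}{x_1x_2x_3}=\frac12\iint\frac{\d x_1\d x_2}{x_1x_2}=I.$$
Here $x_3=1-x_1-x_2$, and the integrals are over $x_1,x_2,x_3\in[\frac16,\frac12]$. For the first equality we multiplied the integrand by $x_1+x_2+x_3$ and used symmetry. For the second we integrated along the lines $6(x_1+x_2)=s$. Discarding the products of five primes in Lemma \ref{lem:minorant}, and using \eqref{eq:irregular} for the primes, we obtain
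$$\sum_{n\text{ regular}}H_0(n)\ge(1-2I-O(\eta))\frac{P}{\log P}.$$

Next, by \eqref{eq:buchstab} and the prime number theorem,
\begin{align*}
\sum_{n\text{ regular}}H_1(n)&\le18\sum_{P^{1/6}<p_1<p_2}\big(\tfrac{13}{30}-x(p_1p_2)\big)_+\sum_{l\le P/(p_1p_2)}\rho_{P^{1/6}}(l)\\
&=(I'+o(1))\frac{P}{\log P}.
\end{align*}
To see the last step, put $s=6x(p_1p_2)$. The weight is then $3(\frac{13}5-s)_+$, the inner sum is asymptotic to $6\omega(6-s)P/(p_1p_2\log P)$, and the pairs weighted by $1/(p_1p_2)$ have limiting density $\int_1^{s/2}\frac{\d t}{t(s-t)}=g(s)$. By Lemma \ref{lem:numerics} we have $1-2I-I'>0.0108$, and the lower bound follows from \eqref{eq:lower}.

For the upper bound, note that $H^+(n)\ge0$ for all $n\le P$, and that $H^+(p)=1$ for $p>R$. By Lemma \ref{lem:sifted},
$$\sum_{p\le P}\xi_p\le R+\sum_{n\le P}\rho_z(n)H^+(n)\xi_n=\kappa\sum_{n\le P}\rho_z(n)H^+(n)+O\Big(\frac{\eta P}{\log P}\Big).$$
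By \eqref{eq:irregular} we may replace $z$ by $P^{1/6}$ and $R$ by $P^{1/2}$ in the last sum, within the same error. By \eqref{eq:buchstab} the sum is then asymptotic to $P/\log P$ times
$$6\omega(6)-\int_1^3\omega(6-s)\d s=4\omega(4)<2.247.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:uniform}]
We may assume that $0\le\phi\le1$ and $m_\X(\phi)>0$. Let $0<\eta<\frac1{100}$. Choose a smooth function $0\le\psi\le1$ on $\X$, constant outside a compact set, with $|\psi-\phi|\le\eta$. Put
$$\xi_n:=\psi(u(n\alpha)a(y)),\qquad\kappa:=m_\X(\psi),\qquad\delta:=\eta^2/30,$$
and let $N^{1-\delta}\le P\le N$.

We apply Theorem \ref{thm:sums} to $\psi-\kappa$. By \eqref{eq:typeI} the left-hand side of \eqref{eq:hypI} is $O_{\psi,\eta}(N^{1-\eta/5})$. For large $N$, the range of $D$ in \eqref{eq:hypII} lies inside $[N^{\eta^2/2},N^{1/6-\eta^2/2}]$. So by \eqref{eq:typeII} the left-hand side of \eqref{eq:hypII} is $O_{\psi,\eta}(N^{1-\eta^2/10})$. Since $P^{1-\delta}\ge N^{1-\eta^2/15}$, both hypotheses hold once $N$ is large in terms of $\psi$ and $\eta$. Proposition \ref{prop:sieve} now gives
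$$0.0108\,m_\X(\phi)-O(\eta)\le\frac1{\pi(P)}\sum_{p\le P}\phi(u(p\alpha)a(y))\le2.247\,m_\X(\phi)+O(\eta),$$
with absolute implied constants. Taking $\eta$ to be a sufficiently small multiple of $m_\X(\phi)$ proves Theorem \ref{thm:uniform}. Theorem \ref{thm:main} follows on letting $N\to\infty$ with $\alpha=y=1/N$ and $P=N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABL} E.~Assing, V.~Blomer, and J.~Li. Uniform Titchmarsh divisor problems. \emph{Adv. Math.}, 393, 2021.

\bibitem{BH} V.~Blomer and G.~Harcos. The spectral decomposition of shifted convolution sums. \emph{Duke Math. J.}, 144:321--339, 2008.

\bibitem{BM} V.~Blomer and D.~Mili\'cevi\'c. The second moment of twisted modular $L$-functions. \emph{Geom. Funct. Anal.}, 25:453--516, 2015.

\bibitem{BSZ} J.~Bourgain, P.~Sarnak, and T.~Ziegler. Disjointness of Moebius from horocycle flows. In \emph{From Fourier Analysis and Number Theory to Radon Transforms and Geometry}, pages 67--83. Springer, 2013.

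\bibitem{Bru} F.~Brumley. Second order average estimates on local data of cusp forms. \emph{Arch. Math.}, 87:19--32, 2006.

\bibitem{CPS} J.~W. Cogdell and I.~Piatetski-Shapiro. \emph{The Arithmetic and Spectral Analysis of Poincar\'e Series}. Academic Press, 1990.

\bibitem{DJ} S.~Datta and S.~Jana. On Fourier asymptotics and effective equidistribution. arXiv preprint, 2024.

\bibitem{DFI95} W.~Duke, J.~B. Friedlander, and H.~Iwaniec. Equidistribution of roots of a quadratic congruence to prime moduli. \emph{Ann. of Math.}, 141:423--441, 1995.

\bibitem{DFI02} W.~Duke, J.~B. Friedlander, and H.~Iwaniec. The subconvexity problem for Artin $L$-functions. \emph{Invent. Math.}, 149:489--577, 2002.

\bibitem{FM} K.~Ford and J.~Maynard. On the theory of prime-producing sieves. arXiv:2407.14368.

\bibitem{FKR} G.~Forni, A.~Kanigowski, and M.~Radziwi{\l}{\l}. Horocycle flow at product of two primes. arXiv:2409.16687.

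\bibitem{GJ} S.~Gelbart and H.~Jacquet. A relation between automorphic representations of $\GL(2)$ and $\GL(3)$. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 11:471--542, 1978.

\bibitem{GM} L.~Grimmelt and J.~Merikoski. Weighted averages of $\SL_2(\R)$ automorphic kernel, Part I: non-oscillatory functions. arXiv:2505.00489.

\bibitem{HB} D.~R. Heath-Brown. A mean value estimate for real character sums. \emph{Acta Arith.}, 72:235--275, 1995.

\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic Number Theory}. American Mathematical Society, 2004.

\bibitem{KR} A.~Kanigowski and M.~Radziwi{\l}{\l}. Density of orbits of horocycle flows at sub-quadratic polynomial times. arXiv:2510.21964.

\bibitem{KS} H.~H. Kim. Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$. With Appendix 1 by D.~Ramakrishnan and Appendix 2 by H.~H. Kim and P.~Sarnak. \emph{J. Amer. Math. Soc.}, 16:139--183, 2003.

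\bibitem{MS} J.~Marklof and A.~Str\"ombergsson. Equidistribution of Kronecker sequences along closed horocycles. \emph{Geom. Funct. Anal.}, 13:1239--1280, 2003.

\bibitem{MV} P.~Michel and A.~Venkatesh. The subconvexity problem for $\GL_2$. \emph{Publ. Math. IH\'ES}, 111:171--271, 2010.

\bibitem{MoV} H.~L. Montgomery and R.~C. Vaughan. \emph{Multiplicative Number Theory I: Classical Theory}. Cambridge University Press, 2007.

\bibitem{SU} P.~Sarnak and A.~Ubis. The horocycle flow at prime times. \emph{J. Math. Pures Appl.}, 103:575--618, 2015.

\bibitem{Vau} R.~C. Vaughan. The $L^1$ mean of exponential sums over primes. \emph{Bull. London Math. Soc.}, 20:121--123, 1988.

\end{thebibliography}

\end{document}
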